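\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FIXP}{\ensuremath{\mathrm{FIXP}}}
\newcommand{\FIXPa}{\ensuremath{\mathrm{FIXP}_a}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{obstacle}{Obstacle}

\title{FIXP-membership via Adaptive Computation:\\ Turing Closure and Undiscounted Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
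We prove that FIXP, the class of exact fixed point problems for algebraic circuits, is closed under polynomial-time Turing reductions. The reduction may compute with real numbers, branch on exact comparisons, and use the real answer to one fixed point query as data for the next. Thus FIXP is precisely what a real RAM can compute in polynomial time with a Brouwer oracle, although the class is defined by continuous maps alone.

Using this characterization, we show that computing the \emph{exact} value of a two-player zero-sum stochastic game \emph{without discounting} is in FIXP. The result covers limit-average, reachability, recursive and parity games. It extends the theorem of Etessami and Yannakakis for discounted games, and it strengthens the recent result that the threshold problem for limit-average games is in $\exists\RR\cap\text{co-}\exists\RR$.
\end{abstract}

\section{Introduction}

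Many of the numbers that describe strategic behavior are irrational. The probabilities in a Nash equilibrium of a three-player game and the value of a stochastic game are algebraic numbers whose degree can be exponential in the size of the game. Etessami and Yannakakis \cite{EY10} introduced the class FIXP in order to compare the difficulty of computing such numbers exactly. A problem is in FIXP if each instance can be turned into an algebraic circuit that maps a cube to itself and whose fixed points all reveal a solution. Computing a Nash equilibrium of a three-player game is complete for the class.

The definition asks for a single continuous map, but the natural route to a solution often has several steps. One may solve an auxiliary game, observe which probabilities vanish, and build a second problem from that observation. One may also solve a perturbed problem and let the perturbation tend to zero. Neither pattern is continuous.

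For the discrete class PPAD the first pattern is harmless, because PPAD is closed under Turing reductions \cite{BJ12,EPRY20}. The proof builds a finite graph whose vertices record the oracle answers received so far. No such encoding is known for exact fixed points, and an exact fixed point problem can have a continuum of solutions that runs across the threshold of a later comparison. The strongest closure theorem for FIXP that we are aware of is due to Batziou, Hansen and H{\o}gh \cite{BHH21}. It permits one fixed point computation followed by an algebraic circuit, that is, by a continuous map.

The standard example of the second pattern is the value of an undiscounted stochastic game. It is the limit of the discounted values as the discount rate tends to zero \cite{BK76,MN81}. The discounted value was among the first problems placed in FIXP \cite{EY10}. For the undiscounted value, the known upper bounds concern approximation and comparison with a rational threshold \cite{AC26,AI26}. A very small discount rate suffices for these two tasks, but in general no positive rate gives the value itself.

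To our knowledge, it has been open both whether FIXP is closed under Turing reductions and whether it contains the undiscounted value. We answer both questions positively.

\subsection{Our Contribution}

We call a real RAM that can ask for exact fixed points of algebraic circuits a \emph{Brouwer machine} (Definition~\ref{def:machine}). Our main result is Theorem~\ref{thm:main}.
\begin{quote}
\emph{A search problem is in \FIXP\ if and only if a Brouwer machine solves it in polynomial time.}
\end{quote}
A membership proof can therefore be written as an ordinary algorithm, with zero tests, rounding, case distinctions and subroutines from FIXP. It follows that \FIXPa, the class of strong approximation problems, is closed under Turing reductions too (Corollary~\ref{cor:turing}).

The theorem cannot be proved by replacing each instruction with a gadget (Section~\ref{sec:obstacles}). Instead, our circuit first performs an infinitesimally perturbed execution. This execution is inexact, but it determines a consistent sequence of branching decisions. A second part of the circuit then moves to an exact execution with the same decisions.

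\subsubsection*{Applications to Stochastic Games}

In Section~\ref{sec:games} we prove the following (Theorem~\ref{thm:games} and Corollary~\ref{cor:games}).
\begin{quote}
\emph{Computing the exact value of a finite two-player zero-sum stochastic game with a limit-average, reachability, recursive or parity objective is in \FIXP.}
\end{quote}
Consequently, any such game can be converted in polynomial time into a three-player normal form game in which \emph{every} Nash equilibrium displays the exact values, up to a known rescaling.

Here the main idea is that the limit can be replaced by a critical value. From a solution of the discounted game, a Brouwer machine builds a small circuit for a rational function that has the undiscounted value as one of its critical values. A rational function has finitely many critical values. Hence any critical point close enough to the intended one yields the exact answer, and a single further query finds such a point.

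\subsection{Related Work}

\paragraph{Closure properties.}
Buss and Johnson \cite{BJ12} established Turing closure for PPA, PPAD, PPADS and PLS; a proof for PPAD is written out in \cite{EPRY20}. The property is not automatic, as it fails for PPP in the black-box setting \cite{FGPR24}. For real RAMs without an oracle and with yes/no output, the polynomial-time class is $\mathrm{P}^{\mathrm{PosSLP}}$ \cite{ABKM09}, and PosSLP reduces to strong approximation of Nash equilibria \cite{EY10}.

\paragraph{Stochastic games.}
Discounted games are due to Shapley \cite{Sha53}, and the undiscounted models to Gillette \cite{Gil57} and Everett \cite{Eve57}. Algorithms that output the exact undiscounted value run in polynomial time when the number of states is fixed \cite{HKLMT11,OB21}. For general limit-average games, Asadi and Chatterjee \cite{AC26} recently showed that comparing the value with a rational number is PosSLP-hard and lies in $\exists\RR\cap\text{co-}\exists\RR$. Asadi and Ibsen-Jensen \cite{AI26} then gave a polynomial-time approximation algorithm, also for parity objectives. Our theorem concerns the value itself, and it implies the upper bound of \cite{AC26} for the threshold problem.

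\paragraph{Techniques.}
We use several existing ideas. Subcircuits that have auxiliary variables and need to be correct only at a fixed point are the \emph{pseudogates} of Filos-Ratsikas, Hansen, H{\o}gh and Hollender \cite{FHHH21}. Our circuit is assembled in this way, and we use their OPT-gate to solve matrix games. Replacing infinitesimals by repeated squaring is a standard device \cite{GV88,EY10,EHMS14}. The proof of Lemma~\ref{lem:round} is a curve selection argument of the kind used by Milnor \cite{Mil68}. That limit payoffs depend only on the leading terms of the strategies is the basis of work on monomial strategies \cite{FM13,OB14,Mil26}. We compute payoffs by the subtraction-free elimination of Grassmann, Taksar and Heyman \cite{GTH85}.

\section{Preliminaries}

We write $\pi(t)=\max(-1,\min(1,t))$ and apply $\pi$ to vectors coordinatewise. For $x\in[-1,1]$ and any $h$,
\begin{equation}\label{eq:clamp}
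x=\pi(x+h)\quad\Longleftrightarrow\quad (h>0\Rightarrow x=1)\ \text{ and }\ (h<0\Rightarrow x=-1).
\end{equation}
The coordinatewise product of two vectors is denoted by $u\circ z$.

\subsection{Real Algebraic Geometry}

We use the following standard facts \cite{BCR98,BPR06}.
\begin{itemize}
\item[-] \emph{Transfer.} A first-order sentence with coefficients in a real closed field holds in that field if and only if it holds in any given real closed extension.
\item[-] \emph{Curve selection.} If $z^*$ lies in the closure of a semialgebraic set $B\subseteq\RR^N$, there is a continuous semialgebraic curve with $z(0)=z^*$ and $z(t)\in B$ for $0<t<1$. On a sufficiently short interval $(0,t_0)$, each coordinate is continuously differentiable and either constant or strictly monotone.
\item[-] \emph{Sard's theorem.} A smooth semialgebraic function on an open subset of $\RR^N$ has finitely many critical values.
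\item[-] \emph{Thom's lemma.} A real root of a nonzero univariate polynomial is determined by the signs that the derivatives of the polynomial take at it.
\end{itemize}

\begin{theorem}[Quantifier elimination, {\cite[Theorem 14.16]{BPR06}}]\label{thm:qe}
Consider a formula with one block of $k$ quantified variables and with $\ell$ free variables, whose polynomials have degree at most $d\ge2$ and integer coefficients of at most $b$ bits. It is equivalent over real closed fields to a quantifier-free formula whose polynomials have degree $d^{O(k)}$ and integer coefficients of $b\,d^{O(k\ell)}$ bits. These bounds do not depend on the number of polynomials.
\end{theorem}

\paragraph{Infinitesimals.}
Order the field $\RR(\eps_1,\dots,\eps_\ell)$ so that each $\eps_i$ is positive and below every positive element of $\RR(\eps_1,\dots,\eps_{i-1})$. Its real closure is denoted by $\RR\langle\eps_1,\dots,\eps_\ell\rangle$. An element is \emph{infinitesimal}, written $o(1)$, if its absolute value is below every positive real. It is \emph{bounded} if its absolute value is below some real. A bounded element $z$ differs by an infinitesimal from a unique real number $\st(z)$, its \emph{standard part}.

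By iterated Puiseux expansion, every nonzero element has the form $c\,\eps^\alpha(1+o(1))$ for a unique real $c\ne0$ and a unique $\alpha\in\mathbb{Q}^\ell$. The \emph{monomial} $\eps^\alpha$ is infinitesimal exactly when the last nonzero entry of $\alpha$ is positive. For a bounded semialgebraic function $f$ on $(0,1)^\ell$ we have $\st f(\eps)=\lim_{t_1\to0^+}\cdots\lim_{t_\ell\to0^+}f(t)$.

Throughout the paper we use an extra infinitesimal $\tau$ that is larger than all the others, and we put
\[
K=\RR\langle\tau,\eps_1,\dots,\eps_\ell\rangle,\qquad E=\RR\langle\eps_1,\dots,\eps_\ell\rangle\subseteq K .
\]
So $E$ consists of the elements of $K$ that are algebraic over $\RR(\eps_1,\dots,\eps_\ell)$. An infinitesimal of $E$ has absolute value at most $\eps_1^{1/m}$ for some positive integer $m$. Therefore
\begin{equation}\label{eq:gap}
z\in E\text{ is infinitesimal}\quad\Longrightarrow\quad|z|<\tau .
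\end{equation}

Infinitesimals can be replaced by doubly exponentially small numbers, as follows.

\begin{lemma}\label{lem:virtual}
There is a polynomial $p$ with the following property. Let $\Phi(X,\theta)$ be a quantifier-free formula in at most $L$ variables, where $\theta=(\theta_1,\dots,\theta_\ell)$. Suppose that its polynomials have degree at most $2^L$ and integer coefficients of at most $2^L$ bits. Put $J=p(L)$ and $\delta_i=2^{-2^{iJ}}$. Then $\forall X\,\Phi(X,\eps)$ holds in $\RR\langle\eps_1,\dots,\eps_\ell\rangle$ if and only if $\forall X\,\Phi(X,\delta)$ holds in $\RR$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:qe}, it suffices to show that $f(\eps)$ and $f(\delta)$ have the same sign for every nonzero $f\in\mathbb{Z}[\theta]$ of degree at most $D$ with coefficients of at most $H$ bits, where $D,H\le2^{\poly(L)}$.

Let $\eps^\alpha$ be the largest monomial of $f(\eps)$. Its coefficient gives the sign of $f(\eps)$. Let $\beta$ be any other exponent of $f$, and let $i$ be the last position where it differs from $\alpha$, so that $\beta_i>\alpha_i$. With $\delta_0=1/2$ we get
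\[
\delta^\beta/\delta^\alpha\le\delta_i\,\delta_{i-1}^{-D}=\delta_{i-1}^{2^J-D}\le2^{D-2^J}.
\]
There are at most $(D+1)^\ell$ terms. So the term with exponent $\alpha$ also gives the sign of $f(\delta)$ once $2^J>D+H+\ell\log_2(D+1)$.
\end{proof}

The numbers $\delta_1,\dots,\delta_\ell$ are obtained from $1/2$ by $\ell J$ squarings.

\subsection{The Class FIXP}

An \emph{algebraic circuit} has gates $+,-,\times,\div,\max,\min$ and rational constants. A \emph{search problem} assigns to each instance $I$, given as a bit string, a nonempty set of solutions in $\RR^{d_I}$. The dimension $d_I$ is polynomially bounded and computable in polynomial time.

\begin{definition}[\cite{EY10}]
A search problem is in \FIXP\ if from $I$ one can compute in polynomial time a circuit for a map $F\colon[-1,1]^n\to[-1,1]^n$, indices $j_1,\dots,j_{d_I}$ and rationals $a_i,b_i$, such that $(a_ix_{j_i}+b_i)_{i\le d_I}$ is a solution of $I$ for every fixed point $x$ of $F$.
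\end{definition}

Allowing other polytopes as domains gives the same class \cite{EY10}. The class \FIXPa\ consists of the discrete search problems that reduce in polynomial time to the following task: given such an $F$ and $k$ in unary, find a rational point within distance $2^{-k}$ of a fixed point.

A \emph{pseudogate} is a circuit with extra inputs and outputs that range over a cube. Its specification must hold whenever the extra outputs equal the extra inputs. We need the following special case of the OPT-gate.

\begin{theorem}[{\cite[Theorem 3.2]{FHHH21}}]\label{thm:opt}
Let $f(x;w)$ be convex and differentiable in $x$ for every $w$, with $\nabla_xf$ given by a circuit. One can construct in polynomial time a pseudogate that, on input $w$, outputs a minimizer of $f(\cdot\,;w)$ over the probability simplex.
\end{theorem}

\section{Brouwer Machines}\label{sec:machines}

In this section we define the machine model and show that it characterizes FIXP. We first explain why a direct simulation fails.

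\subsection{A motivating example and two obstacles}\label{sec:obstacles}

Consider an algorithm that computes an equilibrium of a game, tests whether a certain probability $p$ is zero, and then solves one of two further games according to the outcome. A natural attempt is to simulate the test by a continuous ramp that is very steep.

\begin{obstacle}
No ramp is steep enough.
\end{obstacle}

The first game may have a segment of equilibria on which $p$ takes every value in $[0,1]$. Some fixed point then lies on the ramp, and the rest of the circuit sees neither outcome of the test.

One might hope to do better with pseudogates, which can compute discontinuous correspondences. However, the correspondence of a pseudogate has a closed graph, by compactness, and this excludes a zero test. There is also a topological restriction.

\begin{obstacle}
Even a task with a closed graph may have no pseudogate.
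\end{obstacle}

A complex square root can be computed with a sign test and real square roots. Suppose that a pseudogate returned a square root of $e^{it}$ for every $t\in[0,2\pi]$. Divide the fixed points of its extra variables into those with output $e^{it/2}$ and those with output $-e^{it/2}$. By homotopy invariance, each part has a fixed point index independent of $t$. The parts are exchanged between $t=0$ and $t=2\pi$, so these two integers are equal. But their sum is $1$, a contradiction.

A simulation must therefore treat the execution as a whole. Ours also relies on the instance being a bit string, since that is what makes Lemma~\ref{lem:virtual} applicable.

\subsection{The closure theorem}

\begin{definition}[Brouwer machine]\label{def:machine}
A \emph{Brouwer machine} is a deterministic Turing machine with additional registers that hold real numbers. In one step it can write $0$ or $1$ into a register, add, subtract, multiply or divide two registers, or branch on whether a register is negative, zero or positive. It can also write down an algebraic circuit $F$, with contents of registers as constants, and \emph{query} it. It then receives an arbitrary fixed point of $F$ in $[-1,1]^n$.

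An \emph{execution} is the computation that results from one choice of answers. It is \emph{legal} if the machine never divides by zero and every queried circuit is defined on the cube and maps the cube to itself. The machine is \emph{polynomial} if, for some polynomial $p$, every execution on every instance $I$ is legal, stops within $p(|I|)$ steps, and outputs a vector in $[-R,R]^{d_I}$, where $R=2^{p(|I|)}$. It \emph{solves} a search problem if every execution outputs a solution.
\end{definition}

Without the query instruction, this is the constant-free model of Blum, Shub and Smale \cite{BSS89}. The bound on the output is unavoidable, since the solutions produced by a FIXP reduction satisfy such a bound. Intermediate values are unrestricted.

\begin{theorem}\label{thm:main}
A search problem is in \FIXP\ if and only if some polynomial Brouwer machine solves it.
\end{theorem}

\begin{corollary}\label{cor:turing}
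Both \FIXP\ and \FIXPa\ are closed under polynomial-time Turing reductions.
\end{corollary}

\begin{proof}
A Brouwer machine simulates a call to a problem in \FIXP\ with one query, which gives the first claim. It simulates a call to a problem in \FIXPa\ with one query followed by binary search on each coordinate. At the end it writes the resulting bit string, suitably padded, as a $0/1$ vector. By Theorem~\ref{thm:main}, this vector can be read off from an exact fixed point. Since its entries are integers, it can also be read off from a close enough approximation.
\end{proof}

For applications it is convenient to give the machine infinitesimals. A machine \emph{with parameters} receives, besides $I$, a vector $\theta\in(0,1)^\ell$, where $\ell\le\poly(|I|)$ is computable from $I$ in polynomial time. We call it polynomial if it meets the requirements of Definition~\ref{def:machine} for all $\theta$, with a single polynomial $p$. Executions make sense over any real closed extension of $\RR$. By transfer, they exist there and meet the same requirements.

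\begin{proposition}\label{prop:inf}
Let $M$ be a polynomial Brouwer machine with parameters. Suppose that for every $I$ there is a real vector $v(I)$ such that every execution over $\RR\langle\eps_1,\dots,\eps_\ell\rangle$ with $\theta=\eps$ outputs exactly $v(I)$. Then computing $v(I)$ is in \FIXP.
\end{proposition}

\subsection{Two lemmas}

The first lemma puts machines into a normal form. A \emph{staged system} has variables $y=(y_1,\dots,y_T)$, in $T$ stages of $n$ coordinates each, and possibly parameters $\theta$. It comes with a polynomial-time algorithm. Given $j$ and the signs of all coordinates of $y_1,\dots,y_{j-1}$, this algorithm produces a vector $P_j$ of $n$ polynomials in $(\theta,y_1,\dots,y_j)$, of degree at most $3$ and with coefficients in $\frac12\mathbb{Z}$. A \emph{run} is a point $y$ such that
\[
y_j=\pi\bigl(P_j(\theta,y_1,\dots,y_j)\bigr)\qquad(j=1,\dots,T),
\]
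where each $P_j$ is selected by the signs of $y$ itself. The \emph{output} of the run consists of the first $d_I$ coordinates of $y_T$.

\begin{lemma}\label{lem:normal}
For every polynomial Brouwer machine and instance $I$ there is a staged system of polynomial size, constructible in polynomial time, whose outputs are exactly the outputs of the machine divided by $R$. This holds over every real closed extension of $\RR$.
\end{lemma}

\begin{proof}
The algorithm of the system simulates the discrete part of the machine, with a clock. The content of a register is stored as a quotient $a/b$ with $|a|\le1$ and $0<b\le1$. Here $a$ and $b$ are coordinates, parameters, or the constants $0$ and $1$. A sign test reads the sign of $a$. The sum or difference, product and quotient of $a/b$ and $a'/b'$ are stored as the pairs
\[
\bigl(\tfrac12(ab'\pm a'b),\ \tfrac12bb'\bigr),\qquad(aa',\ bb'),\qquad(aa'b',\ ba'^2).
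\]
Each entry is a new coordinate, defined as $\pi$ of the displayed polynomial. All these polynomials take values in $[-1,1]$, so $\pi$ has no effect. For a maximum, we add a coordinate $m=\pi(ab'-a'b-1)$. Then $m+1=\max(0,ab'-a'b)$, and the pair $(a'b+m+1,\ bb')$ stores the result. Minima reduce to maxima.

A query $F$ becomes a single stage. It contains coordinates $x_i$ for the inputs of $F$ and coordinates as above for all its gates. If $(a_i,b_i)$ is the pair of the $i$th output gate, the equation for $x_i$ is
\[
x_i=\pi(x_i+a_i-x_ib_i).
\]
Given $x$, the gate coordinates are determined one after another and have their intended values. Then $a_i-x_ib_i=b_i(F_i(x)-x_i)$, with $b_i>0$ and $F_i(x)\in[-1,1]$. By \eqref{eq:clamp}, the equation holds if and only if $F_i(x)=x_i$.

By induction on the stages, runs and executions correspond to each other. In particular, all divisions met in a run are legal. Finally, we let the machine end by querying the constant map whose value is its output divided by $R$. Padding with zero coordinates and idle stages makes all stages equally wide and makes this query stage $T$.
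\end{proof}

The second lemma is our tool for passing from approximate to exact solutions. It says that in a tiny box around a zero of a nonnegative function, \emph{every} stationary point is a zero.

\begin{lemma}[Rounding]\label{lem:round}
Let $g$ be a real rational function that is defined and nonnegative near $z^*\in\RR^N$, with $g(z^*)=0$. Let $z^\circ,\rho,\kappa\in K^N$, where each $\kappa_i$ is positive, each $\rho_i$ is a positive infinitesimal, and $|z^\circ_i-z^*_i|\le\rho_i$. If $\xi\in[-1,1]^N$ and $z=z^\circ+\rho\circ\xi$ satisfy
\[
\xi=\pi\bigl(\xi-\kappa\circ\nabla g(z)\bigr),
\]
then $g(z)=0$.
\end{lemma}

\begin{proof}
Let $B$ be the set of real points $z$ near $z^*$ such that
\begin{equation}\label{eq:bad}
g(z)>0\qquad\text{and}\qquad(z_i-z_i^*)\,\partial_ig(z)\le0\quad\text{for all }i .
\end{equation}
Suppose that $z^*$ is in the closure of $B$, and take a curve $z(t)$ by curve selection. For small $t>0$, each derivative $z_i'(t)$ is zero or has the sign of $z_i(t)-z_i^*$. Hence $\frac{d}{dt}g(z(t))=\sum_i\partial_ig(z(t))\,z_i'(t)\le0$. This gives $g(z(t))\le g(z^*)=0$, a contradiction. So there is a real $r>0$ such that no point within distance $r$ of $z^*$ satisfies \eqref{eq:bad}. By transfer the same is true over $K$, where $g$ is also nonnegative near $z^*$.

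Now let $z$ be as in the statement. It is infinitesimally close to $z^*$. If $\partial_ig(z)>0$, then $\xi_i=-1$ by \eqref{eq:clamp}, and so $z_i=z_i^\circ-\rho_i\le z_i^*$. In the same way, $\partial_ig(z)<0$ implies $z_i\ge z_i^*$. Thus $z$ satisfies the second condition in \eqref{eq:bad}, and it must violate the first.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

A problem in \FIXP\ is solved by a machine that makes one query. For the converse, Lemma~\ref{lem:normal} gives a staged system without parameters, with $N=nT$ coordinates. We construct a circuit such that every fixed point contains the output of a run.

\paragraph{High-level idea.}
We perturb the $N$ equations of the system by independent infinitesimals $\eps_1,\dots,\eps_N$. This forces every solution $y$ into the field $E$, where by \eqref{eq:gap} no element can lie on a ramp placed at scale $\tau$. The circuit can then read the signs of $\st(y)$, which is a true run. We do not know how to compute $\st(y)$ itself. However, any nearby point that satisfies the same equations is also a run, and Lemma~\ref{lem:round} supplies such a point.

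\paragraph{Construction of the circuit.}
For now $\tau,\eps_1,\dots,\eps_N$ are treated as symbols. The inputs are $y,\xi\in[-1,1]^N$ and $o\in[-1,1]^{d_I}$. Define the ramps
\[
s^+(u)=\min\bigl(1,\max(0,u/\tau-1)\bigr),\qquad s^-(u)=s^+(-u).
\]
The circuit computes its outputs $(\bar y,\bar\xi,\bar o)$ as follows.
\begin{enumerate}
\item For each $j$, take a polynomial-size Boolean circuit that maps the signs of $y_1,\dots,y_{j-1}$ to the binary digits of the coefficients of $P_j$. Evaluate it with $\min$, $\max$ and $1-(\cdot)$, using the values $s^\pm$ of these coordinates as sign bits. Form the coefficients as the appropriate linear combinations of the digits. Altogether this gives polynomials $Q_1,\dots,Q_N$ in formal variables $Y_1,\dots,Y_N$, one for each coordinate. From here on, the subscript $i$ refers to a single coordinate.
\item Set $\bar y_i=\pi(Q_i(y)+\eps_i)$ for $i=1,\dots,N$.
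\item Let $\mathcal L$ be the list of the $4N$ polynomials $Y_i$, $Y_i-1$, $Y_i+1$ and $Q_i-Y_i$. Put
\[
g(Y)=\sum_{f\in\mathcal L}\bigl(1-s^+(f(y))-s^-(f(y))\bigr)\,f(Y)^2 .
\]
\item Set $w=y+\tau\xi$ and $\bar\xi=\pi(\xi-\nabla g(w))$, where the gradient is taken in $Y$.
\item Let $\bar o$ be $\pi$ applied to the output coordinates of $w$.
\end{enumerate}
The circuit has polynomial size and divides only by $\tau$. It maps the cube to itself, whether or not the sign bits are Boolean.

\paragraph{Fixed points.}
Consider a fixed point over $K=\RR\langle\tau,\eps_1,\dots,\eps_N\rangle$. By \eqref{eq:gap}, every bounded $u\in E$ satisfies
\begin{equation}\label{eq:signs}
(s^+(u),s^-(u))=\begin{cases}(1,0)&\text{if }\st(u)>0,\\(0,0)&\text{if }\st(u)=0,\\(0,1)&\text{if }\st(u)<0.\end{cases}
\end{equation}

\begin{claim}\label{cl:run}
We have $y\in E^N$. The point $y^*=\st(y)$ is a run, and the $Q_i$ are the polynomials selected by its signs.
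\end{claim}

\begin{proof}
Let $E_j\subseteq E$ be the field of elements of $K$ that are algebraic over $\RR(\eps_1,\dots,\eps_{nj})$. We show by induction that the coordinates of stage $j$ lie in $E_j$.

Suppose that this holds for the earlier stages. By \eqref{eq:signs}, their sign bits are Boolean and encode the signs of their standard parts. So the polynomials $Q_i$ of stage $j$ are those selected by $y^*$. In particular, they have rational coefficients.

Let $A$ be the set of coordinates $i$ of stage $j$ with $|y_i|<1$. The other coordinates of the stage equal $\pm1$. For $i\in A$ we have $\eps_i=y_i-Q_i(y)$. Hence the field $E_{j-1}(y_i:i\in A)$ contains the $|A|$ elements $\eps_i$, $i\in A$, and these are algebraically independent over $E_{j-1}$. The field is generated over $E_{j-1}$ by $|A|$ elements, so these $\eps_i$ form a transcendence basis. Therefore $y_i\in E_j$ for all $i\in A$, which completes the induction.

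Taking standard parts in $y_i=\pi(Q_i(y)+\eps_i)$ gives $y_i^*=\pi(Q_i(y^*))$ for all $i$. So $y^*$ is a run.
\end{proof}

\begin{claim}\label{cl:exact}
The point $w$ is a run over $K$, and $o$ is its output.
\end{claim}

\begin{proof}
For $f\in\mathcal L$, the element $f(y)$ lies in $E$ and has standard part $f(y^*)$. By \eqref{eq:signs}, $g$ is the sum of $f^2$ over those $f\in\mathcal L$ that vanish at $y^*$. It is thus a nonnegative real polynomial with $g(y^*)=0$. By \eqref{eq:gap}, $|y_i-y_i^*|<\tau$ for all $i$. Lemma~\ref{lem:round}, with $z^\circ=y$, $\rho_i=\tau$ and $\kappa_i=1$, now gives $g(w)=0$.

So every $f\in\mathcal L$ that vanishes at $y^*$ vanishes at $w$. Every other $f\in\mathcal L$ has the same sign at both points, because $w-y^*$ is infinitesimal. The signs of the $Y_i$ show that $w$ selects the same polynomials as $y^*$. By \eqref{eq:clamp}, the signs of $Y_i\pm1$ and $Q_i-Y_i$ determine whether $Y_i=\pi(Q_i(Y))$ holds. These equations hold at $y^*$, so they hold at $w$. Finally, $w$ lies in the cube, so $o=\bar o$ is its output.
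\end{proof}

\paragraph{Removing the infinitesimals.}
Claim~\ref{cl:exact} is a universal sentence about the inputs and the gate values of the circuit. It says that if they satisfy the gate equations and form a fixed point in the cube, then $w$ is a run with output $o$. The gate equations are Boolean combinations of conditions of degree at most $2$. Being a run is a disjunction, over the $3^N$ sign patterns, of Boolean combinations of conditions of degree at most $3$. The number of variables and the length of all coefficients are polynomial.

By Lemma~\ref{lem:virtual}, the sentence remains true over $\RR$ when $(\tau,\eps_1,\dots,\eps_N)$ is replaced by $(\delta_1,\dots,\delta_{N+1})$. We compute these numbers inside the circuit with polynomially many squarings. For every real fixed point of the resulting circuit, $Ro$ is the output of an execution, and hence a solution. This proves the theorem.\qed

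\subsection{Proof of Proposition~\ref{prop:inf}}

Take the staged system of $M$ and fix an output coordinate $s$. Consider the formula ``some run with parameters $\theta$ has $V$ as output coordinate $s$''. By Theorem~\ref{thm:qe}, it is equivalent to a quantifier-free formula in $(\theta,V)$ with degrees and bit lengths at most $2^{\poly(|I|)}$.

For $\theta=\eps$, this formula defines the single point $v_s/R$, where $v=v(I)$. Hence one of its polynomials $f$ has $f(\eps,\cdot)\not\equiv0$ and $f(\eps,v_s/R)=0$, since otherwise the formula would hold on an interval. The $\eps_i$ are algebraically independent over $\RR$, and $v_s$ is real. So when $f$ is viewed as a polynomial in $\theta$, all its coefficients vanish at $v_s/R$. One of them is a nonzero polynomial in $\mathbb{Z}[V]$. By Thom's lemma, the condition $V=v_s/R$ can be expressed by sign conditions on this polynomial and its derivatives. Their degrees and bit lengths are again at most $2^{\poly(|I|)}$.

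The statement ``every run with parameters $\theta$ has output $v/R$'' therefore has the form required by Lemma~\ref{lem:virtual}, with $L$ a fixed polynomial in $|I|$. We need only this bound and never compute the formula. The statement holds for $\theta=\eps$, so it holds for $\theta=\delta$. The machine that computes $\delta$ and then runs $M$ always outputs $v(I)$, and Theorem~\ref{thm:main} applies.\qed

\section{Applications to Stochastic Games}\label{sec:games}

We now apply the closure theorem to undiscounted games. A pseudogate that takes the game as input cannot compute the value, because the value is not continuous in the transition probabilities. For instance, a chain that moves to its target with probability $p$ in each step reaches the target with probability $1$ if $p>0$, and with probability $0$ if $p=0$.

We work with state-dependent discount rates, which lets us treat all objectives together.

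\paragraph{The model.}
A \emph{stochastic game} has finite sets of states $S$ and actions $A,B$, rational rewards $r(s,a,b)$, rational transition probabilities $q(t\mid s,a,b)$, and a map $\chi\colon S\to\{1,\dots,k\}$ with $k\le|S|$. Given rates $\lambda\in(0,1)^k$, write $\lambda_s$ for $\lambda_{\chi(s)}$. In state $s$, the two players simultaneously choose actions $a$ and $b$. With probability $\lambda_s$ the game stops, and the second player pays $r(s,a,b)$ to the first. Otherwise the next state is drawn from $q(\cdot\mid s,a,b)$.

For $v\in\RR^S$, define the matrix $M_s(v)$ by
\[
M_s(v)_{ab}=\lambda_s\,r(s,a,b)+(1-\lambda_s)\sum_{t\in S}q(t\mid s,a,b)\,v_t .
\]
Shapley \cite{Sha53} showed that the vector of values $v(\lambda)$ is the unique solution of the equations $v_s=\val M_s(v)$, where $\val$ is the value of a matrix game. It is a bounded semialgebraic function of $\lambda$. The \emph{limit value} is
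\[
v^*=\lim_{\lambda_1\to0^+}\cdots\lim_{\lambda_k\to0^+}v(\lambda).
\]

\begin{theorem}\label{thm:games}
Computing the exact limit value $v^*$ of a stochastic game is in \FIXP.
\end{theorem}

For $k=1$, the limit value is the value of the game whose payoff is the limit-average of the rewards \cite{BK76,MN81}. Reachability games and Everett's recursive games are limit-average games in which only absorbing states have nonzero rewards. The value of a concurrent parity game is the limit value of a game that can be constructed in linear time, with the rates ordered by priority \cite{AHM03,GZ05}; see also \cite{ACSS24}.

\begin{corollary}\label{cor:games}
Computing the exact values of limit-average, reachability, recursive and parity games is in \FIXP. Given such a game, one can construct in polynomial time a three-player normal form game such that, in every Nash equilibrium, each value is a known rational affine function of one designated probability. Comparing a value with a rational threshold is in $\exists\RR\cap\text{\rm co-}\exists\RR$.
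\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{thm:games} and the reductions just cited. The second follows from the \FIXP-completeness of three-player Nash equilibrium \cite{EY10}. For the third, all fixed points give the same value. So each outcome of the comparison is equivalent to the existence of a fixed point that exhibits it.
\end{proof}

\subsection{Membership in FIXP -- the proof of Theorem~\ref{thm:games}}

An increasing affine change of the rewards changes the values in the same way. We may therefore assume that all rewards lie in $[1/3,2/3]$.

We describe a machine with parameters $(\tau,\eps_1,\dots,\eps_k)$ and show that it outputs exactly $v^*$ over $K=\RR\langle\tau,\eps_1,\dots,\eps_k\rangle$. The theorem then follows from Proposition~\ref{prop:inf}. The machine sets $\lambda_i=\eps_i/(1+\eps_i)$ and $\mu=\min_i\lambda_i$. We write $v=v(\lambda)$. This vector lies in $E^S$, and $\st(v)=v^*$.

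\paragraph{Solving the discounted game.}
The first query has inputs $v'\in[-1,1]^S$ and $(x_s,y_s)_{s\in S}$, together with the extra variables of the OPT-gates of Theorem~\ref{thm:opt}. It replaces $x_s$ by a best response to $y_s$ in $M_s(v')$, replaces $y_s$ by a best response to $x_s$, and replaces $v'_s$ by $x_s^\top M_s(v')y_s$. We apply $\pi$ to these outputs so that the query is legal. At a fixed point $\pi$ has no effect and $v'_s=\val M_s(v')$ for all $s$. So the machine obtains $v$.

The strategies returned by this query need not lie in $E$, so we discard them. A second query, built from OPT-gates in the same way, computes for each $s$ a saddle point $(x_s,y_s)$ of
\[
h_s(x',y')=x'^\top M_s(v)\,y'-\mu^2\|x'\|_2^2+\mu^2\|y'\|_2^2
\]
over the two simplices. This function is strictly concave in $x'$ and strictly convex in $y'$, so the saddle point is unique. Its data lie in the real closed field $E$. By transfer, the entries of $x$ and $y$ lie in $E$ as well.

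For stationary strategies $x',y'$ over $K$, let $\gamma(x',y')$ be their payoff vector. It is the unique solution of $\gamma_s=x_s'^\top M_s(\gamma)y'_s$ for $s\in S$.

\begin{claim}\label{cl:optimal}
For all stationary $x',y'$ and all $s$, we have $\gamma_s(x,y')\ge v_s-2\mu$ and $\gamma_s(x',y)\le v_s+2\mu$.
\end{claim}

\begin{proof}
On the simplices, $h_s$ differs from its bilinear part by at most $\mu^2$. So the inequality $h_s(x'_s,y_s)\le h_s(x_s,y'_s)$ gives $x_s'^\top M_s(v)y_s\le x_s^\top M_s(v)y'_s+2\mu^2$. Maximizing over $x'_s$ yields $x_s^\top M_s(v)y_s'\ge v_s-2\mu^2$.

Let $\gamma=\gamma(x,y')$, and let $s$ be a state attaining $\Delta=\max_t(v_t-\gamma_t)$. If $\Delta>0$, then
\[
\Delta\le2\mu^2+x_s^\top\bigl(M_s(v)-M_s(\gamma)\bigr)y_s'\le2\mu^2+(1-\mu)\Delta .
\]
Hence $\Delta\le2\mu$. The second inequality is symmetric.
\end{proof}

The machine carries out the remaining steps separately for each initial state $s_0$.

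\paragraph{A subtraction-free circuit for the payoff.}
Using zero tests, the machine finds the supports of all $x_s$ and $y_s$. Let $p\in E^N$ be the vector of their positive entries. Any positive vector $z$ with the same index set defines stationary strategies with these supports, by normalizing each player's weights in each state. We write $z_{sa}$ for the weights of the first player and $z_{sb}$ for those of the second.

Introduce two terminal states $\top$ and $\bot$. For $s,t\in S$, with sums over the supports, put
\begin{gather*}
W(s,t)=\sum_{a,b}z_{sa}z_{sb}\,q(t\mid s,a,b),\\
W(s,\top)=\eps_{\chi(s)}\sum_{a,b}z_{sa}z_{sb}\,r(s,a,b),\qquad
W(s,\bot)=\eps_{\chi(s)}\sum_{a,b}z_{sa}z_{sb}\,(1-r(s,a,b)).
\end{gather*}
Row $s$ of $W$ sums to $(1+\eps_{\chi(s)})(\sum_az_{sa})(\sum_bz_{sb})$. With $\gamma_\top=1$ and $\gamma_\bot=0$, the payoff equations therefore read
\[
\sum_{t\ne s}W(s,t)(\gamma_t-\gamma_s)=0\qquad(s\in S),
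\]
where $t$ now includes the terminal states. We eliminate the states $u\in S\setminus\{s_0\}$ one at a time \cite{GTH85}. Substituting the equation of $u$ into the others replaces $W(s,t)$, for all remaining $s\neq u$ and $t\notin\{s,u\}$, by
\[
W(s,t)+\frac{W(s,u)\,W(u,t)}{\sum_{t'\ne u}W(u,t')}.
\]
The denominator is positive because $W(u,\top)>0$. When only $s_0$ is left, $\gamma_{s_0}=W(s_0,\top)/(W(s_0,\top)+W(s_0,\bot))$.

After omitting terms that are identically zero, this is a polynomial-size circuit $\Gamma(z,\eps)$ for the payoff $\gamma_{s_0}$. It has only the gates $+,\times,\div$ and positive rational constants. Every gate is positive on positive inputs.

\paragraph{Keeping the leading terms.}
The machine evaluates $\Gamma$ at $(p,\eps)$ and inspects each addition gate. If one summand is less than $\tau$ times the other, it deletes the smaller summand from that gate. Call the resulting circuit $\widehat\Gamma$, and define
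\[
\varphi(z)=\widehat\Gamma(z,1,\dots,1).
\]
This is a rational function with rational coefficients, smooth on the positive orthant.

For the analysis, write $p=m\circ z^\circ$, where each $m_i$ is a monomial in $\eps$ and $z^\circ\in E^N$ has a positive standard part $z^*$. The machine computes none of $m$, $z^\circ$ and $z^*$. Call an element or a vector over $K$ \emph{moderate} if it is bounded and its standard part is positive.

\begin{claim}\label{cl:leading}
For every moderate $z$, we have $\Gamma(m\circ z,\eps)=\varphi(z)+o(1)$ and $\widehat\Gamma(m\circ z,\eps)=\varphi(z)$.
\end{claim}

\begin{proof}
For a gate $h$, let $\varphi_h(z)$ be its value in $\widehat\Gamma(z,1,\dots,1)$. This value is moderate when $z$ is. We show by induction that there is a monomial $m_h$ such that, for all moderate $z$, the value of $h$ on input $(m\circ z,\eps)$ is
\[
m_h\,\varphi_h(z)(1+o(1))\ \text{ in }\Gamma,\qquad\text{and exactly}\qquad m_h\,\varphi_h(z)\ \text{ in }\widehat\Gamma .
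\]
This is immediate for inputs, constants, products and quotients. Let $h=h_1+h_2$. At $z=z^\circ$, the ratio of the two summands in $\Gamma$ is an element of $E$, and it equals $m_{h_1}/m_{h_2}$ times a moderate factor.

If $m_{h_1}=m_{h_2}$, the ratio is moderate. Then neither summand is deleted, and we take $m_h=m_{h_1}$. Otherwise we may assume by symmetry that $m_{h_1}/m_{h_2}$ is infinitesimal. Then the ratio is less than $\tau$ by \eqref{eq:gap}, so $h_1$ is deleted. For every moderate $z$, this summand contributes only a factor $1+o(1)$ to the value of $h$ in $\Gamma$, and we take $m_h=m_{h_2}$.

The output of $\Gamma$ lies in $[1/3,2/3]$, so its monomial is $1$.
\end{proof}

\begin{claim}\label{cl:critical}
We have $\varphi(z^*)=v^*_{s_0}$ and $\nabla\varphi(z^*)=0$.
\end{claim}

\begin{proof}
Split $z=(c,d)$ into the weights of the first and second player, and split $z^\circ$ and $z^*$ likewise. For a positive real vector $c$, the weights $m\circ(c,d^\circ)$ describe some strategy of the first player against $y$ itself. By Claim~\ref{cl:optimal}, its payoff is at most $v_{s_0}+2\mu$. Taking standard parts in Claim~\ref{cl:leading} gives the first of the inequalities
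\[
\varphi(c,d^*)\le v^*_{s_0}\le\varphi(c^*,d)\qquad\text{for all positive real }c,d,
\]
and the second is symmetric. Hence $\varphi(z^*)=v^*_{s_0}$. Moreover, $c^*$ maximizes $\varphi(\cdot,d^*)$ and $d^*$ minimizes $\varphi(c^*,\cdot)$ on open sets, so the gradient vanishes.
\end{proof}

\paragraph{Finding a critical point.}
The machine builds circuits for
\[
\psi(u)=\widehat\Gamma(p\circ u,\eps),\qquad G(u)=\sum_{i=1}^N\bigl(u_i\,\partial_i\psi(u)\bigr)^2,
\]
and for $\nabla G$, by differentiating gate by gate. These circuits have polynomial size and are defined for all positive $u$. The last query is the map
\[
\xi\ \longmapsto\ \pi\bigl(\xi-\nabla G(\mathbf 1+\tau\xi)\bigr)
\]
on $[-1,1]^N$. On receiving the answer $\xi$, the machine outputs $\pi(\psi(\mathbf 1+\tau\xi))$. For any parameters in $(0,1)$, the vector $\mathbf 1+\tau\xi$ is positive, all steps are legal, and the output lies in $[-1,1]$. So the machine is polynomial.

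\begin{claim}
Over $K$, the output is exactly $v^*_{s_0}$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:leading}, $\psi(u)=\varphi(z^\circ\circ u)$ for all moderate $u$, and these $u$ form an open set. Consequently $G(u)=g(z^\circ\circ u)$, where
\[
g(z)=\sum_{i=1}^N\bigl(z_i\,\partial_i\varphi(z)\bigr)^2 .
\]
This is a nonnegative real rational function, and $g(z^*)=0$ by Claim~\ref{cl:critical}. Each $z_i^*/z_i^\circ-1$ is an infinitesimal of $E$, so $|z_i^\circ-z_i^*|\le\tau z_i^\circ$ by \eqref{eq:gap}. Also $\nabla G(u)=z^\circ\circ\nabla g(z^\circ\circ u)$.

We can thus apply Lemma~\ref{lem:round} with $\rho=\tau z^\circ$ and $\kappa=z^\circ$. It shows that $z=z^\circ\circ(\mathbf 1+\tau\xi)$ satisfies $g(z)=0$. Since $z$ is positive, $\nabla\varphi(z)=0$.

By Sard's theorem, the critical values of $\varphi$ on the positive real orthant form a finite set $C\subset\RR$. The statement that every critical value of $\varphi$ on the positive orthant belongs to $C$ transfers to $K$. Hence $\varphi(z)$ is a real number, and so it equals its standard part:
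\[
\psi(\mathbf 1+\tau\xi)=\varphi(z)=\st\varphi(z)=\varphi(z^*)=v^*_{s_0}.
\]
This number lies in $[1/3,2/3]$, so $\pi$ leaves it unchanged.
\end{proof}

Theorem~\ref{thm:games} now follows from Proposition~\ref{prop:inf}.\qed

\section{Conclusion and Future Work}

We have shown that FIXP coincides with polynomial time on a real RAM with a Brouwer oracle, and that it contains the exact values of undiscounted stochastic games.

We have not shown that FIXP is closed under arbitrary limits. Our argument for stochastic games uses two special features: payoffs can be computed without subtraction, and optimal strategies form a saddle point. Trembling-hand perfect equilibria \cite{EHMS14} are defined by comparing payoffs, where cancellation matters, and we do not know whether they can be computed exactly in FIXP. Our construction also produces only the values. The critical point it finds need not describe asymptotically optimal strategies, and it would be interesting to compute the exact coefficients of such strategies in FIXP. Finally, one may ask whether the Borsuk--Ulam classes studied in \cite{BHH21} have a similar machine characterization.

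\end{document}
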